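# A gap of sharp order between Dirichlet and Neumann eigenvalues on arbitrary domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dirichlet and Neumann eigenvalues of every bounded open set in $\mathbb R^d$, $d\ge2$, satisfy $\mu_{k+\lceil ck^{1-1/d}\rceil}<\lambda_k$ for all $k$, where $c>0$ depends only on $d$. The exponent is optimal. This settles a conjecture of Freitas and Gama. It also proves the conjectured inequality $\mu_{k+d}\le\lambda_k$ for all $k\ge k_0(d)$, uniformly in the domain.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a nonempty bounded open set. Let $\lambda_1\le\lambda_2\le\dots$ and $0=\mu_1\le\mu_2\le\dots$ be its Dirichlet and Neumann eigenvalues. If the Neumann spectrum is not discrete, the $\mu_j$ are the min–max values. Put
$$N_D(\lambda)=\#\{j:\lambda_j\le\lambda\},\qquad N_N(\lambda)=\#\{j:\mu_j<\lambda\}.$$

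**Previous results.**

* Friedlander [Fr] and Filonov [Fi1] proved $\mu_{k+1}<\lambda_k$. This has remained the best inequality valid for all domains and all $k$; see [Ro2].
* Payne [Pa] ($d=2$) and Levine and Weinberger [LW] proved $\mu_{k+d}\le\lambda_k$ for convex domains. This is conjectured for all domains [LMP, Conjecture 3.2.42]. Rohleder [Ro1, Ro2] proved it for simply connected planar domains. For that class Tang and Wang [TW] recently obtained Pólya's inequalities.
* Tang and Zhang [TZ] and Filonov [Fi3] proved $\mu_3<\lambda_1$. Filonov [Fi2] obtained an index shift of order $(e/2)^d$ in large dimensions when $k=1$ or $\Omega$ is convex. Hatcher [Ha] found the order of the shift for $k=1$ on convex domains.
* Safarov and Filonov [SF] proved $N_N-N_D\ge C_\Omega\lambda^{(d-3)/2}$ on Lipschitz domains. The conjectured exponent is $(d-1)/2$; see [SF, Remark 4.3] and [FG].
* Freitas and Gama [FG] obtained a shift $\lfloor C_\Omega k^{1-3/d}\rfloor$ for $d\ge4$. Under a non-periodicity condition on the billiard flow, they obtained a shift of order $k^{1-1/d}$ for $k\ge k_*(\Omega)$.

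Freitas and Gama conjectured a shift $\lfloor c_dk^{1-1/d}\rfloor$ for all $k$ and all domains [FG, Conjecture 1]. They also conjectured a refinement involving the perimeter for convex planar domains [FG, Conjecture 2]. We prove both conjectures.

Measure the boundary at the scale of the wavelength by
$$\mathcal P(\Omega,\lambda)=\lambda^d\,\big|\{(x,y)\in\Omega\times(\mathbb R^d\setminus\Omega):|x-y|<\lambda^{-1/2}\}\big| .$$

**Theorem 1.** *There is $c=c(d)>0$ such that $N_N(\lambda)-N_D(\lambda)\ge c\,\mathcal P(\Omega,\lambda)$ for every bounded open $\Omega$ and every $\lambda>0$.*

**Corollary 2.** *With constants $c>0$ and $k_0$ depending only on $d$:*

1. *$N_N(\lambda)-N_D(\lambda)\ge c|\Omega|^{1-1/d}\lambda^{(d-1)/2}$ for all $\lambda>0$.*
2. *$\mu_{k+\lceil ck^{1-1/d}\rceil}<\lambda_k$ for all $k\ge1$. In particular, $\mu_{k+d}<\lambda_k$ for $k\ge k_0$.*
3. *If $\Omega$ is convex, the shift in 2 can be replaced by $\lceil c|\partial\Omega|(k/|\Omega|)^{1-1/d}\rceil$.*

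Counting lattice points for a cube shows that the exponents are optimal. We do not compute the constants, so $\mu_{k+d}\le\lambda_k$ remains open for $k<k_0(d)$.

**Method.** Lakshtanov and Vainberg [LV], generalizing [Fr], count transmission eigenvalues by relating a difference of counting functions to the negative index of a Dirichlet-to-Neumann operator. We use the same principle, and our task is to bound that index from below.

The Dirichlet-to-Neumann form vanishes on plane waves, which suggests a trace argument; compare [SF, Fi2]. On a general domain, however, a few large negative eigenvalues could balance the trace. We therefore use damped waves and move the damping into the complement of $\Omega$. Section 5 treats domains for which $\widehat{1_\Omega}$ has substantial mass at frequencies that scatter one plane wave into another. Section 6 treats the remaining domains by first-order perturbation.

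## 2. Reduction and notation

By scaling, take $\lambda=1$. Write $\chi=1_\Omega$, $E=\mathbb R^d\setminus\Omega$, $D=-i\nabla$, and $P=-\Delta-1$, with symbol $P(\xi)=|\xi|^2-1$. Let $\mathbb S$ be the unit sphere and $\mathbb B_R$ the closed ball of radius $R$. Unless stated otherwise, constants in $\lesssim$ depend only on $d$. Put
$$q(u,v)=\int_\Omega(\nabla u\cdot\nabla\bar v-u\bar v).$$
A *solution* is a function $u\in H^1(\Omega)$ with $Pu=0$ in $\Omega$. Let $m$ be the supremum of the dimensions of spaces of solutions on which $q$ is negative definite. This is the negative index of the Dirichlet-to-Neumann map whenever that map is defined.

**Lemma 3** (Friedlander, Filonov). $N_N(1)-N_D(1)\ge m$.

*Proof.* Solutions are $q$-orthogonal to $H_0^1(\Omega)$. Add a $j$-dimensional negative space of solutions to the span of the first $k=N_D(1)$ Dirichlet eigenfunctions. The sum is direct, and $q\le0$ on it.

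If $N_N(1)<k+j$, some nonzero element of the sum is orthogonal to the Neumann spectral subspace of $[0,1)$. It then has $q=0$, so it lies in $H_0^1$ and is a Neumann eigenfunction with eigenvalue 1. Its extension by zero is a compactly supported solution of $Pu=0$ in $\mathbb R^d$, which is impossible. ∎

We may assume $m<\infty$. Then $q\ge0$ on a space of solutions of codimension $m$, namely the $q$-orthogonal complement of a maximal negative space.

### Weights

Fix a positive radial Schwartz function $\varphi$ with $\int\varphi=1$ and Fourier support in $\mathbb B_{1/10}$. Let $K=c\,\varphi*\langle x\rangle^{-d-3/2}$, normalized by $\int K=1$. Define
$$\rho=\varphi*\chi,\qquad\gamma=\rho1_E,\qquad w=K*\gamma,\qquad B=\int\gamma=\int w.$$
Fix a smooth radial function $0\le\Phi\le1$, equal to 1 on $\mathbb B_2$ and supported in $\mathbb B_3$. Put $\Phi_1=\Phi(\cdot/3)$. The same letters denote the corresponding Fourier multipliers.

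A *weight* is a function $\varpi=K*f$, where $0\le f\le1$ is nonzero and rapidly decreasing. Write $\|u\|_\varpi^2=\int\varpi|u|^2$. Weights satisfy
$$\varpi(x)\lesssim\langle x-y\rangle^{d+3/2}\varpi(y),\qquad K*\varpi\lesssim\varpi.$$
Hence Schwartz multipliers are bounded on $L^2(\varpi^{\pm1})$, and translations have polynomially bounded norms, uniformly over all weights. We also use
$$\theta^dK\lesssim K_\theta:=\theta^dK(\theta\,\cdot)\lesssim\theta^{-3/2}K\qquad(0<\theta\le1).\tag{2.1}$$

**Lemma 4.** *We have $B\asymp\mathcal P(\Omega,1)$, $\|\chi(\cdot+e)-\chi\|_1\lesssim\langle e\rangle B$ for $e\in\mathbb R^d$, and $K*|\chi-\rho|\lesssim w$. If $k$ is Schwartz and $\int k=0$, then $|k*\chi|\le C_kw$.*

*Proof.* Put $\delta_e=K*|\chi(\cdot+e)-\chi|$. The function $|\chi(\cdot+e)-\chi|$ is the sum of $\chi(\cdot+e)1_E$ and a translate of $\chi(\cdot-e)1_E$. Hence $\int_{|e|<1}\delta_e\,de\lesssim w$.

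Since $\delta_{e+e'}\le\delta_{e'}+\delta_e(\cdot+e')$, averaging gives $\delta_e\lesssim w$ for $|e|\le\frac12$. Iteration gives $\delta_e\lesssim\langle e\rangle^{d+3}w$. The same argument without $K$ gives $\|\chi(\cdot+e)-\chi\|_1\lesssim\langle e\rangle\mathcal P$. The integrals of this last norm against $\varphi(e)$ and $1_{|e|<1}$ are $2B$ and $2\mathcal P$, so $B\asymp\mathcal P$.

Integrating the bound on $\delta_e$ against $\varphi$ and $|k|$ bounds $K*|\chi-\rho|$ and $K*|k*\chi|$ by multiples of $w$. Applying the latter bound to the derivatives of $k$ and using the local Sobolev inequality gives the pointwise bound. ∎

So Theorem 1 follows from
$$m\gtrsim B.\tag{2.2}$$

*Deduction of Corollary 2.* Choose $R$ with $|\mathbb B_R|=2|\Omega|$. The mean of $|\Omega\cap(\Omega+e)|$ over $e\in\mathbb B_R$ is at most $|\Omega|/2$. Lemma 4 therefore gives $|\Omega|\lesssim(1+|\Omega|^{1/d})B$. Since (2.2) also forces $m\ge1$, part 1 follows. Part 2 follows by taking $\lambda=\lambda_k$ and using $|\Omega|\lambda_k^{d/2}\gtrsim k$ [LY].

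A convex domain of inradius $r$ has $\lambda_1\ge\pi^2/(4r^2)$ [Pr]. So if $\lambda_k=1$, we may assume $\mathbb B_1\subset\Omega$. Every line meeting $\frac12\Omega$ then meets $\Omega$ in a segment of length at least 1. For $|e|<1$, the volume $|\Omega\setminus(\Omega+e)|$ is thus at least $2^{1-d}|e|$ times the area of the projection of $\Omega$ along $e$. Cauchy's projection formula gives $\mathcal P\gtrsim|\partial\Omega|$. Rescaling and [LY] give part 3. ∎

### Two function spaces

Let $\mathcal X$ be the completion of $C_c^\infty(\mathbb R^d)$ in the norm
$$\|z\|_{\mathcal X}^2=\int(w+|\chi-\rho|)(|z|^2+|\nabla z|^2).$$
Let $\mathcal Y=\mathcal X^*$ and $\|z\|_\#^2=\|z\|_{\mathcal X}^2+\|Pz\|_{\mathcal Y}^2$. Then $L^2(1/w)\subset\mathcal Y\subset H^{-1}$. By Lemma 4, Schwartz multipliers map $L^2(w)\to\mathcal X$ and $\mathcal Y\to L^2(1/w)$, and $|\nabla\rho|\lesssim w$. Consequently
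$$q(z,y)=\int(\chi-\rho)(\nabla z\cdot\nabla\bar y-z\bar y)+\langle Pz,\rho y\rangle-\int\bar y\,\nabla\rho\cdot\nabla z=O(\|z\|_\#\|y\|_{\mathcal X}).\tag{2.3}$$
For smooth functions we also have
$$\nabla u\cdot\nabla\bar v-u\bar v=\tfrac12\Delta(u\bar v)+\tfrac12(\bar v\,Pu+u\,\overline{Pv}).\tag{2.4}$$

### Fields

A *field* is a linear map from a Hilbert space of parameters into functions. For a field $u$, the notation $\|u\|$ means the operator norm into the indicated space, and $\|u\|^{\rm HS}$ means the Hilbert–Schmidt (HS) norm. Forms evaluated on fields are regarded as forms on the parameters.

To *remove $J$ dimensions* is to restrict to a closed subspace of codimension at most $J$, where $J>0$ is real. We use the following elementary facts.

* A map or form with HS norm $X$ has norm at most $X/\sqrt J$ after a suitable removal of $J$ dimensions.
* Removing $J$ dimensions changes the trace of a form $T$ by at most $\min(J\|T\|,\sqrt J\|T\|_{\rm HS})$. It changes the HS norm by at most $2\sqrt J\|T\|$.

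## 3. A Hilbert–Schmidt estimate

Fix a weight $\varpi$. Let $R_0=(P-i0)^{-1}$ be the outgoing resolvent. It maps $L^2(1/\varpi)$ to $L^2(\varpi)$, with a norm that we never use, and $\operatorname{Im}\langle R_0f,f\rangle\ge0$.

For $0<\tau\le1$, let $\mathcal H_\tau$ consist of the functions
$$u=R_0f+\int_{\mathbb S}e^{ix\cdot\xi}\,\mathsf g(\xi)\,dS(\xi),$$
where $\mathsf g\in L^2(\mathbb S)$ and $f\in L^2(1/\varpi)$ has Fourier support in $\mathbb B_3$. Give it the Hilbert norm
$$[u]_\tau^2=\|\mathsf g\|_2^2+\tau\|u\|_\varpi^2+\tau^{-1}\|Pu\|_{1/\varpi}^2.$$

**Lemma 5.** *The following hold uniformly in $\varpi,\tau,\tau'$.*

(a) *$\|u\|_\infty\lesssim[u]_\tau$.*

(b) *Let $g=\operatorname{div}G$ with $g,G\in L^1\cap L^2$. Suppose that $\hat g(\eta)=0$ for $\big||\eta|-2\big|<\delta$, where $0<\delta<1$. Then the form $\int gu\overline{u'}$ on $\mathcal H_\tau\times\mathcal H_{\tau'}$ has HS norm $\lesssim\delta^{-N_0}\|G\|_2$, with $N_0=N_0(d)$.*

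The proof of (b) is an interaction Morawetz argument, in the spirit of [CKSTT, PV].

*Proof.* In this proof, $\lesssim$ allows a factor $\delta^{-C(d)}$.

*Localization.* Write $1=a_0+\sum a_\nu$ on $\mathbb B_3$. Here $a_\nu$ is supported within $\delta/100$ of a point $\xi_\nu\in\mathbb S$, and $a_0$ vanishes within $c\delta$ of $\mathbb S$. Division by $P(\xi)$ gives $\|a_0(D)u\|_2\lesssim[u]_\tau$.

Consider $v=a_\nu(D)u$ in coordinates $x=(x',t)$ in which $\xi_\nu$ has positive last coordinate and $|\xi'_\nu|\le1-\delta/4$. Choose a real $h\in C_c^\infty$ equal to $\sqrt{1-|\xi'|^2}$ for $|\xi'|\le1-\delta/8$. On the support of $a_\nu$ we have $P=(\xi_d+h)(\xi_d-h)$, and $R_0$ is given by the forward Duhamel integral. Thus, for $[u]_\tau\le1$,
$$\partial_tv=ih(D')v+f,\quad\|f\|_{1/\varpi}\lesssim\tau^{1/2},\quad\|v\|_\varpi\lesssim\tau^{-1/2},\quad\sup_t\|v(t)\|_2\lesssim1.\tag{3.1}$$
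The last bound is the energy inequality, since the energy at $t=-\infty$ is controlled by $\mathsf g$. Bernstein's inequality, with $\delta=\frac12$, gives (a).

For (b), we may replace $g$ by $\Phi_1g$, so that $\|g\|_2\lesssim\|G\|_2$. By (a), the map $u\mapsto g\,a_\nu(D)u\in L^2$ has HS norm $\lesssim\|g\|_2$, also for $\nu=0$. This handles all pairs involving $a_0$. Pairs with $|\xi_\nu-\xi_{\nu'}|>2-\delta/2$ contribute zero. For any other pair, take the $t$-axis along $\xi_\nu+\xi_{\nu'}$. Then (3.1) applies to both pieces.

Let $v_i,v_j'$ be these pieces of orthonormal bases, and let $(c_{ij})$ be a finite array with $\sum|c_{ij}|^2=1$. By duality it suffices to show that
$$\|\nabla\varrho\|_2\lesssim1,\qquad\text{where }\varrho=\sum c_{ij}v_i\overline{v'_j}.$$

*The two-particle equation.* Put $\Gamma(t,x',y')=\sum c_{ij}v_i(x',t)\overline{v_j'(y',t)}$. Then
$$\partial_t\Gamma=iH\Gamma+F_1+F_2,\qquad H=h(D_{x'})-h(-D_{y'}),$$
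where $F_1=\sum c_{ij}f_i(x',t)\overline{v'_j(y',t)}$ and $F_2$ is analogous. Applying (3.1) first in $y'$ and then in $(x',t)$ gives
$$\sup_t\|\Gamma(t)\|_2\lesssim1,\qquad\int\varpi(x',t)|\Gamma|^2\lesssim\tau^{-1},\qquad\int\frac{|F_1|^2}{\varpi(x',t)}\lesssim\tau.$$
The same bounds hold with $y',\tau',F_2$.

Let $z=x'-y'$ and $\psi(z)=\sqrt{R^2+|z|^2}$, with $R\ge1$. Since $\psi$ is 1-Lipschitz, $M=i[H,\psi]$ is dominated by convolutions with rapidly decreasing kernels in $x'$ and in $y'$. So $M$ is bounded on $L^2$ and on both weighted spaces. Integrating $\frac d{dt}\langle M\Gamma,\Gamma\rangle$ over any bounded interval yields
$$\int\big\langle-[H,[H,\psi]]\Gamma,\Gamma\big\rangle\,dt\lesssim1.\tag{3.2}$$

*Positivity.* Take the Fourier transform in $y'$ at fixed $z$, with dual variable $\eta$. On $\Gamma_\eta(z)$, the operator $H$ is the multiplier $H_\eta(\xi)=h(\xi)-h(\xi-\eta)$. All its derivatives are $\lesssim|\eta|$.

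Put $V=\nabla H_\eta$. The operator $-[H,[H,\psi]]-V(D)\cdot\psi''V(D)$ has Fourier kernel $\hat\psi(\xi-\tilde\xi)$ times
$$\big((\xi-\tilde\xi)\cdot V(\xi)\big)\big((\xi-\tilde\xi)\cdot V(\tilde\xi)\big)-\big(H_\eta(\xi)-H_\eta(\tilde\xi)\big)^2.$$
Taylor expansion at the midpoint shows that this vanishes to fourth order on the diagonal. It therefore equals $\sum_{|\mathbf i|=4}(\xi-\tilde\xi)^{\mathbf i}r_{\mathbf i}(\xi,\tilde\xi)$, where the derivatives of $r_{\mathbf i}$ are locally $\lesssim|\eta|^2$.

Since $\Gamma_\eta$ has Fourier support in the unit ball, we may cut off $r_{\mathbf i}$ and expand it in a Fourier integral. Using $|\partial^{\mathbf i}\psi|\lesssim\psi^{-3}$ and $\psi(z+e)\le(1+|e|)\psi(z)$, we bound the corresponding form by a multiple of $|\eta|^2\int\psi^{-3}|\Gamma_\eta|^2$, uniformly in $R$.

On the other hand, $\psi''\ge R^2\psi^{-3}$. On the Fourier support of $\Gamma_\eta$ we have $V=\mathsf A\eta$, where $\mathsf A=\int_0^1h''(\xi-s\eta)\,ds\le-I$. A cutoff of $\mathsf A^{-1}$ is a bounded multiplier on $L^2(\psi^{-3})$, so
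$$|\eta|^2\int\psi^{-3}|\Gamma_\eta|^2\lesssim\int\psi^{-3}|V(D)\Gamma_\eta|^2.$$
Choose $R=C\delta^{-C}$ large enough to absorb the error. Then (3.2) gives
$$\iiint|\eta|^2\psi^{-3}|\Gamma_\eta|^2\,dz\,d\eta\,dt\lesssim1.$$

By the bounded Fourier support, this controls the $L^2(d\eta\,dt)$ norms of $\eta\Gamma_\eta(0)$ and $(H_\eta\Gamma_\eta)(0)$. By (a) and Cauchy–Schwarz, the restrictions of $F_1,F_2$ to $z=0$ are also bounded in $L^2$. These bounds control $\nabla_{x'}\varrho$ and $\partial_t\varrho$. ∎

Define $\operatorname{Op}[g,p]$ by
$$\widehat{\operatorname{Op}[g,p]u}(\zeta)=(2\pi)^{-d}\int\hat g(\zeta-\xi)\,p(\xi,\zeta)\,\hat u(\xi)\,d\xi .$$
We identify it with the form $\langle\operatorname{Op}[g,p]u,u'\rangle$ on $\mathcal H_\tau\times\mathcal H_{\tau'}$. Put $N_1=N_0+d+2$.

**Lemma 6.** *Let $g\in L^1\cap L^2$ and $p\in C_c^\infty$.*

(i) *$\operatorname{Op}[g,p]$ has trace norm at most $C_p\|g\|_1$, and Lemma 5(b) holds for it with an extra factor $C_p$. Here $C_p$ involves finitely many Schwartz seminorms of $p$.*

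(ii) *If $p(\xi,\xi)\equiv0$, then $\operatorname{Op}[g,p]=\sum\operatorname{Op}[\partial_jg,p_j]$ with $p_j\in C_c^\infty$. If $|k|\le AK$ and $\int k=0$, then $k=\operatorname{div}\mathbf k$ with $\|\mathbf k\|_1\lesssim A$.*

(iii) *Suppose $c\in C_c^\infty$ vanishes at $0$, and vanishes to order $N_1$ on $|\eta|=2$. Then the form $\int(c(D)g)\,u\overline{u'}$ has HS norm at most $C_c\|g\|_2$.*

*Proof.* For (i), Fourier expansion of $p$ writes the operator as a superposition of translations composed with multiplication by $g$. Now apply Lemma 5.

Part (ii) follows from Taylor's formula and from $\int|x|K<\infty$.

For (iii), split $c$ smoothly and dyadically in the distance $\delta$ to $|\eta|=2$. Each piece contributes $O(\delta^{N_1-N_0})\|g\|_2$, and the kernel of the remainder tends to zero in $L^1$. ∎

## 4. Test fields

We balance damping by forcing, as in the fluctuation–dissipation relation. With $x=(x',t)$ and $v=(v_1,v_2)$, consider
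$$\partial_tv=i\big(\mathsf h(D')+\mathsf V(t)\big)v-\mathsf C^*\mathsf Cv+\sqrt2\,\mathsf C^*\mathsf n.\tag{4.1}$$
Here $\mathsf h=\operatorname{diag}(h_1,h_2)$, and each $h_j$ is a real constant plus a real $C_c^\infty$ function. The operator $\mathsf V(t)$ is self-adjoint, $\mathsf C$ is a matrix function of $x$, and $\int(\|\mathsf V(t)\|+\|\mathsf C(t)\|^2)\,dt<\infty$.

We regard $v$ as a field whose parameters are $\mathsf n\in L^2$ and $\lim_{t\to-\infty}e^{-it\mathsf h}v(t)\in L^2$. The energy identity gives
$$\sup_t\|v(t)\|_2+\|\mathsf Cv\|_2\lesssim1.\tag{4.2}$$

Let $u=a_1(D)v_1+a_2(D)v_2$ with $a_j\in C_c^\infty(\mathbb R^d)$. Its *covariance* is $A(x,y)=\sum_iu^{(i)}(x)\overline{u^{(i)}(y)}$, the sum running over an orthonormal basis of parameters. When $\mathsf V=\mathsf C=0$, it equals
$$A^0(x,y)=\int e^{i\xi\cdot(x-y)}d\nu(\xi),$$
where $\nu$ is the sum of the measures $(2\pi)^{1-d}|a_j|^2d\xi'$ on the graphs $\xi_d=h_j(\xi')$.

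**Lemma 7.** (a) *$|A|\le C$.*

(b) *Suppose that the entries of $\mathsf V$ and $\mathsf C^*\mathsf C$ are sums of multiplications by functions $O(\alpha\varpi)$, possibly composed with $C_c^\infty$ multipliers in $x'$. Then $|A-A^0|(x,y)\le C\alpha\varpi(x)\langle x-y\rangle^{C(d)}$.*

(c) *Suppose that $\mathsf V$ is a multiplication operator and $\mathsf s\ge\max_j\int|x'||\check h_j|$. Then, for every $M$, we have $|A(x,y)|\le C_M\langle x-y\rangle^{-M}$ when $|x'-y'|\ge20\mathsf s|x_d-y_d|$.*

*The constants grow at most polynomially in $\mathsf s^{\pm1}$ and in finitely many seminorms of the symbols.*

*Proof.* Let $S(t,t')$, $t\ge t'$, be the contractive propagator of the homogeneous equation. The operator $v(t)v(t)^*$ solves a linear differential equation with source $2\mathsf C^*\mathsf C$. The identity solves the same equation and has the same value at $-\infty$. Hence $v(t)v(t)^*=I$, and $v(t)v(t')^*=S(t,t')$ for $t\ge t'$. So $A$ is obtained by testing $S$ against the Schwartz kernels of the $a_j$. This proves (a).

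For (b), use Duhamel's formula with the free propagator on the right. The polynomially weighted norms of a freely propagated Schwartz function grow polynomially in time, and $\varpi(y)\lesssim\langle x-y\rangle^{d+3/2}\varpi(x)$.

For (c), we use the Combes–Thomas argument [CT]. Take two sets in $\mathbb R^{d-1}$ at distance $L\ge\max(1,10\mathsf s|t-t'|)$. Truncating $\check h_j$ at radius $\sqrt L$ changes $S$ by $O_M(|t-t'|L^{-M})$. Conjugate the truncated generator by $e^\phi$, where $\phi$ is bounded with Lipschitz constant $L^{-1/2}$. This changes the generator by at most $2\mathsf s/\sqrt L$ in norm. So the truncated propagator between the two sets has norm at most $e^{-\sqrt L/2}$. Testing against the Schwartz kernels gives (c). ∎

A *beam* with damping $\tau\varpi$ is the following case of (4.1), with $\mathcal V(t)$ self-adjoint:
$$\begin{aligned}\partial_tv_1&=i(h+\mathcal V)v_1+\tau\varpi v_2,\\ \partial_tv_2&=i(h+\mathcal V)v_2-\tau\varpi(v_1+v_2)+\sqrt{2\tau\varpi}\,\mathsf n .\end{aligned}\tag{4.3}$$
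The second component keeps the forcing out of the equation for $v_1$. We have
$$\tfrac d{dt}\operatorname{Re}\langle v_1,v_2\rangle=\tau\int\varpi\big(|v_2|^2-|v_1|^2-\operatorname{Re}v_1\bar v_2\big)\,dx'+\operatorname{Re}\langle v_1,\sqrt{2\tau\varpi}\,\mathsf n\rangle .$$
Together with (4.2), this gives
$$\|v_1\|_\varpi+\|v_2\|_\varpi\lesssim\tau^{-1/2}.\tag{4.4}$$

Finally, suppose that $a$ is supported in $\mathbb B_3\cap\{|\xi'|<1\}$ and that $h_j=\pm\sqrt{1-|\xi'|^2}$ on its support. Then Duhamel's formula shows that $a(D)v_j\in\mathcal H_\tau$. Its density $\mathsf g$ is controlled by the energy at $t=\mp\infty$, hence by (4.2).

## 5. Domains that scatter

**Proposition 8.** *For each $\delta\in(0,1)$ there is $c=c(d,\delta)>0$ such that*
$$\int_{\delta<|\eta|<2-\delta}|\hat\chi|^2\ge\delta B\quad\Longrightarrow\quad m\ge cB.$$

The plan is to construct two fields. If $m$ is small, a certain nonnegative form has very small trace on the first field and is not too large on the second. Yet it couples the two strongly, which contradicts Cauchy–Schwarz.

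*Proof.* We choose, in this order, a small $\beta=\beta(d)$, an integer $N\ge50/\beta$, a small $w_0$, and a small $\varepsilon$. Put $\theta=\varepsilon^\beta$. In this section, constants may depend on $\delta,\beta,N,w_0$. We write $X\lessapprox Y$ for $X\lesssim\theta^{-C}Y$, where **the exponent $C$ depends only on $d$**. Assume, for a contradiction, that $m\le\varepsilon^{20}B$.

Let $F_0$ be the union of the unit lattice cubes that meet $\{w\ge w_0\}$. Then $|F_0|\lesssim B$. Choose a ball of radius at least 2 whose indicator has Fourier transform vanishing on $|\eta|=2$. Let $\varkappa$ be the $N_1$-fold convolution of its normalized indicator. Put
$$W=\varkappa*1_{F_0},\qquad\varpi=K*W,$$
and let $F$ be the union of the unit cubes meeting $\operatorname{supp}W$. Then $W\lesssim\varpi\lesssim w$. Moreover, $W\gtrsim1$ on $F_0+\mathbb B_1$ and $\varpi\gtrsim1$ on $F$. The spaces $\mathcal H_\tau$ refer to $\varpi$. Define
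$$\mathsf a=\tfrac12\Delta\big(2+\tfrac12\Delta\big)^{N_1}\Phi_1\chi,\qquad\mathcal A(u,u')=\int\mathsf a\,u\overline{u'}.$$

By Lemma 4, $|\mathsf a|+|\Phi_1\nabla\chi|\le C(d)w$. In particular, $\int_{F_0^c}|\mathsf a|^2\le C(d)w_0B$, so the hypothesis makes $F_0$ nonempty when $w_0$ is small. By Lemma 6,
$$\mathcal A\ \text{ and }\ \int(\varpi-W)u\overline{u'}\ \text{ have HS norm }\lesssim\sqrt B\ \text{ on every }\mathcal H_\tau\times\mathcal H_{\tau'}.\tag{5.1}$$
For the second form, write $\varpi-W=(K-\varphi)*W+(\varphi*W-W)$ and use parts (ii) and (iii).

### Step 1. Approximate positivity

Call a field $u$ with values in $\mathcal H_\tau$ *admissible* if
$$Pu=\Phi\sum_{|\mathbf i|\le2N+1}\partial^{\mathbf i}\sigma_{\mathbf i},$$
where the *source* $\sigma=(\sigma_{\mathbf i})$ is a field in $L^2(F)$. Put $\|u\|_*^2=\|u\|_\varpi^2+\|\sigma\|_2^2+\varepsilon^{40}\|u\|_w^2$.

We claim that, after removing $\lesssim\varepsilon^{20}B$ dimensions, there is a nonnegative form $\mathcal A^+$ on the parameters such that, for any two values $u,u'$ of the field,
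$$|(\mathcal A^+-\mathcal A)(u,u')|\lessapprox\|\sigma\|_2\|u'\|_*+\|u\|_*\|\sigma'\|_2.\tag{5.2}$$

Put $\partial_0=1$. For $I\in\{0,\dots,d\}^{N_1}$, let $\partial_I$ be the corresponding product of derivatives, and put $\sigma^I=\partial_I\sum\partial^{\mathbf i}\sigma_{\mathbf i}$. Splitting $\sigma$ over the cubes $Q\subset F$ gives $\sigma^I=\sum_Q\sigma^I_Q$.

Since $K*1_E\ge w\gtrsim1$ on $F$, each $Q$ lies in a ball $\tilde Q$ of bounded radius with $|E\cap\tilde Q|\gtrsim1$. The Remez inequality [BG] states that
$$\sup_{\tilde Q}|p|\le(4d|\tilde Q|/|E'|)^n\sup_{E'}|p|$$
for polynomials $p$ of degree at most $n$ and measurable $E'\subset\tilde Q$. Together with Chebyshev's inequality, it gives $\sup_{\tilde Q}|p|\le C^n\|p\|_{L^2(E\cap\tilde Q)}$.

By the Riesz representation theorem, there is therefore $s_Q\in L^2(E\cap\tilde Q)$, linear in $\sigma$, with the same moments as $\sigma_Q^I$ up to order $n$ and with $\|s_Q\|_2\le C^n\|\sigma\|_{L^2(Q)}$. Put $s=\sum s_Q$. Taylor expansion of $\check\Phi$ gives
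$$\|s\|_{1/\varpi}\le C^n\|\sigma\|_2,\qquad\|\Phi(s-\sigma^I)\|_{1/w}\le\frac{C^n}{n!}\|\sigma\|_2.$$
Take the largest $n$ with $C^n\le\theta^{-1}$. For small $\varepsilon$ we then have $C^n/n!\le\varepsilon^{40}$. Define
$$u_I=\partial_Iu+y_1+y_2,\qquad y_1=(1-\Phi)P^{-1}s,\qquad y_2=R_0\Phi(s-\sigma^I).$$
Then $Pu_I=s$ vanishes in $\Omega$, so $u_I$ is a solution.

We have $\|y_1\|_{1/\varpi}+\|\nabla y_1\|_{1/\varpi}\lessapprox\|\sigma\|_2$. To bound $y_2$, apply Lemma 5(a) with the weight $w$. It shows that the form $\|\cdot\|_w^2$ has trace $\lesssim B$ on the corresponding space $\mathcal H_\tau$. After removing $C\tau B$ dimensions, we thus have $\tau\|y_2\|_w^2\le\frac12[y_2]_\tau^2$, that is, $\|y_2\|_w\le\tau^{-1}\|Py_2\|_{1/w}$. Taking $\tau=\varepsilon^{20}$ gives $\|y_2\|_\#\lesssim\varepsilon^{20}\|\sigma\|_2$.

After removing $m$ further dimensions for each $I$, the form $\mathcal A^+=\sum_Iq(u_I,u_I')$ is nonnegative. Repeated use of (2.4) shows that $\sum_Iq(\partial_Iu,\partial_Iu')=\mathcal A(u,u')$, up to the error in (5.2). The terms containing $y_1$ are bounded by Cauchy–Schwarz, and those containing $y_2$ by (2.3). This proves the claim.

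### Step 2. Absorbing a source

Let $f\in L^2(1/\varpi)$ have Fourier support in $\mathbb B_3$, and let $V\in\{\varpi,W\}$. Since $\operatorname{Im}R_0\ge0$, the operator $1-i\tau V^{1/2}\Phi R_0\Phi V^{1/2}$ is invertible. So we can solve
$$z=R_0(f+i\tau\Phi V\Phi z).\tag{5.3}$$
The solution satisfies
$$\tau\|\Phi z\|_V^2\le|\langle z,f\rangle|,\qquad\|z-\Phi z\|_\varpi\lesssim\|Pz\|_{1/\varpi}\lesssim\|f\|_{1/\varpi}+\tau\|\Phi z\|_V.$$
For $V=\varpi$, it follows that
$$\tau\|z\|_\varpi^2\lesssim|\langle z,f\rangle|+\|f\|_{1/\varpi}^2.\tag{5.4}$$
For $V=W$, it follows that
$$[z]_\tau^2\lesssim|\langle z,f\rangle|+\tau^{-1}\|f\|_{1/\varpi}^2+\tau\Big|\int(\varpi-W)|\Phi z|^2\Big|.$$
By (5.1), the last term can be absorbed after removing $\lesssim\tau^2B$ dimensions. We then have
$$Pz=f+\Phi\sigma,\quad\sigma\in L^2(F),\qquad\tau^{1/2}[z]_\tau+\|\sigma\|_2\lesssim\|f\|_{1/\varpi}.\tag{5.5}$$

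Steps 3 and 4 work in any orthonormal frame. We choose the frame in Step 5.

### Step 3. A wide field

Let $0\le\iota\le1$ be smooth, equal to 0 on $(-\infty,1]$ and to 1 on $[4,\infty)$. Put
$$r=1-|\xi'|^2,\qquad h=\sqrt r\,\iota(4r/\theta^2),\qquad\ell(r)=r^N\iota(r/\theta^2).$$
Then $h^2=r$ on the support of $\ell$. With $t=x_d$, consider the following case of (4.1):
$$\partial_tv_\pm=\pm ihv_\pm+\sigma+\sigma_\pm,$$
$$\sigma=-\varepsilon W(v_++v_-)+\sqrt{2\varepsilon W}\,\mathsf n_0,\qquad\sigma_\pm=-\varepsilon^7\varpi v_\pm+\sqrt{2\varepsilon^7\varpi}\,\mathsf n_\pm .$$
Put $Y=v_++v_-$ and $U=\Phi\,\ell(r)Y$. By (4.2),
$$\|Y\|_W\lesssim\varepsilon^{-1/2},\quad\|v_\pm\|_\varpi\lesssim\varepsilon^{-7/2},\quad\|\sigma\|_{1/\varpi}\lesssim\varepsilon^{1/2},\quad\|\sigma_\pm\|_{1/\varpi}\lesssim\varepsilon^{7/2}.$$
Moreover,
$$(D_t^2-h^2)Y=-2iD_t\sigma-i\sum_\pm(D_t\pm h)\sigma_\pm.\tag{5.6}$$

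The symbol $\ell(r)$ is almost a polynomial on $\mathbb S$. Precisely,
$$\ell(r)=\xi_d^{2N}-P(\xi)b(\xi)+\big(\ell(\xi_d^2)-\xi_d^{2N}\big),$$
where $b$ is the divided difference of $\ell$ at $\xi_d^2$ and $r$. The derivatives of the last term are $\lessapprox\theta^{2N}\le\varepsilon^{100}$. Hence, with $U_1=2i\Phi bD_t\sigma$,
$$P(U-U_1)=-2i\Phi D_t^{2N+1}\sigma+f,\qquad\|f\|_{1/\varpi}\lessapprox\varepsilon^{7/2}.$$
Let $U_2$ be given by (5.5) for this $f$ and $\tau=\varepsilon^6$. This removes $\lesssim\varepsilon^{12}B$ dimensions. The field $\tilde U=U-U_1-U_2$ is admissible, its source has norm $\lessapprox\varepsilon^{1/2}$, and
$$[U_1]_1+[U_2]_{\varepsilon^6}\lessapprox\varepsilon^{1/2},\qquad\|\tilde U\|_\varpi\lessapprox\varepsilon^{-7/2},\qquad[\tilde U]_{\varepsilon^4}\lessapprox\varepsilon^{-3/2}.\tag{5.7}$$

We also need the bound
$$\|U\|_{L^2(F_0)}\lessapprox\varepsilon^{-1/2}.\tag{5.8}$$
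To prove it, choose a radial $\phi\in C_c^\infty$ supported in $\mathbb B_1$ with $\hat\phi=1$ on $\mathbb S$. Then
$$\Phi\ell(r)-\hat\phi\,\xi_d^{2N}=(\Phi-\hat\phi)\ell(r)+\hat\phi\,(h^{2N}-\xi_d^{2N})+\hat\phi\,(\ell(r)-h^{2N}).$$
The first two terms are Schwartz multiples of $\xi_d^2-h^2$, and the third has seminorms $\lessapprox\theta^{2N}$. By (5.6), $\|U-(D_t^{2N}\phi)*Y\|_\varpi\lessapprox\varepsilon^{1/2}$. Now (5.8) follows from the bound on $\|Y\|_W$.

### Step 4. A narrow beam

The speed $\mathsf s$ of the wide field is at most $\theta^{-C_1}$ for some $C_1=C_1(d)\ge1$. Put $\vartheta=\theta^{C_1+1}$ and $\varpi'=K_\vartheta*W$. By (2.1), $\varpi\lessapprox\varpi'\lessapprox\varpi$.

Take a beam (4.3) **with time variable $x_1$**, with $\mathcal V=0$, damping $\varepsilon^{10}\varpi'$, and symbol
$$h_0=1+\big(\sqrt{1-|\xi''|^2}-1\big)\Phi(\xi''/\vartheta),\qquad\xi''=(\xi_2,\dots,\xi_d).$$
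Its speed is $O(\vartheta)$. Let $a$ be a rescaled bump function supported within $\vartheta$ of $e_1$, normalized so that $u=a(D)v_1$ has a probability measure $\nu$. Let $u_2$ be $v_2$ smoothly cut off to frequencies within $2\vartheta$ of $e_1$, with cutoff equal to 1 within $3\vartheta/2$. By (4.4) and the Fourier support of $\varpi'$,
$$[u]_{\varepsilon^{10}}+[u_2]_{\varepsilon^{10}}\lessapprox1,\qquad Pu=\varepsilon^{10}c(D)(\varpi'u_2),\qquad c=-i(\xi_1+h_0)a.$$

Write $Pu=\Phi\sigma_0+f_0$, where $\sigma_0=\varepsilon^{10}Wc(D)u_2$ and
$$f_0=\varepsilon^{10}[c(D),\varpi']u_2+\varepsilon^{10}\Phi\big((\varpi'-W)c(D)u_2\big).$$
Lemma 7(a) gives $\|\sigma_0\|_2^{\rm HS}+\|f_0\|_{1/\varpi}^{\rm HS}\lessapprox\varepsilon^{10}\sqrt B$. Apply Lemma 6(ii) to the commutator, and the proof of (5.1) to the other term. This shows that the form $\langle f_0,y\rangle$, $y\in\mathcal H_\tau$, has HS norm $\lessapprox\varepsilon^{10}\sqrt B$ for every $\tau$.

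Let $\tau_j=2^{-j}$ for $0\le j\le J$, where $\tau_J\asymp\varepsilon^{10}$. Let $z_j$ solve (5.3) with $V=\varpi$, $\tau=\tau_j$ and $f=f_0$. Put $y_0=z_0$, $y_j=z_j-z_{j-1}$, and
$$X=\varepsilon^{10}\sqrt B+\max_j\tau_j^{1/2}\|z_j\|_\varpi^{\rm HS}.$$
For $j\ge1$ we have $Py_j=i\Phi\varpi\Phi(\tau_jz_j-\tau_{j-1}z_{j-1})$. Hence $[y_j]_{\tau_j}^{\rm HS}\lessapprox X$, and this also holds for $j=0$.

Sum (5.4) over an orthonormal basis, insert $z_j=\sum_{i\le j}y_i$, and use the HS bound for $\langle f_0,y\rangle$. Since $J\lessapprox1$, this gives $X^2\lessapprox\varepsilon^{10}\sqrt B\,X$. Thus $X\lessapprox\varepsilon^{10}\sqrt B$.

Now $Pz_J=f_0+f_1$ with $\|f_1\|_{1/\varpi}^{\rm HS}\lessapprox\varepsilon^{15}\sqrt B$. Let $y_{J+1}$ be given by (5.5) for $-f_1$ and $\tau_{J+1}:=\tau_J$. The field $\tilde u=u-\sum_{j\le J+1}y_j$ is admissible. After removing $\lessapprox\varepsilon^{20}B$ dimensions, its source $\tilde\sigma$ and the corrections satisfy
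$$\|\tilde\sigma\|_2^{\rm HS}+[y_j]_{\tau_j}^{\rm HS}\lessapprox\varepsilon^{10}\sqrt B,\qquad[y_j]_{\tau_j}\lessapprox1.\tag{5.9}$$

### Step 5. The two fields interact

Let $A_u,A_U$ be the covariances of $u,U$ before any removal. The measure associated with $U$ is $d\nu'=(2\pi)^{1-d}\ell(\zeta_d^2)^2|\zeta_d|\,dS(\zeta)$.

For every $z=x-y$, Lemma 7(c) applies to at least one of the two fields. Otherwise we would have
$$|z_1|\le|z'|<20\theta^{-C_1}|z_d|\le C\theta|z_1|,$$
which is impossible for small $\theta$. Thus $A_u\overline{A_U}$ and $A^0_u\overline{A^0_U}$ both decay rapidly. Taking the geometric mean of this bound and the one from Lemma 7(b) gives
$$\big|A_u\overline{A_U}-A_u^0\overline{A_U^0}\big|(x,y)\lessapprox\varepsilon^{1/2}\langle x-y\rangle^{-d-1}.$$
For real $g\in L^1\cap L^2$, Schur's test therefore yields
$$\Big|\,\Big\|\int gu\bar U\Big\|_{\rm HS}^2-\mathcal I(g)\Big|\lessapprox\varepsilon^{1/2}\|g\|_2^2,\qquad\mathcal I(g)=\iint|\hat g(\xi-\zeta)|^2d\nu(\xi)\,d\nu'(\zeta).\tag{5.10}$$

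Averaging $\mathcal I(g)$ over all frames gives $\int_{|\eta|<2}\Lambda(|\eta|)|\hat g(\eta)|^2d\eta$. Here $\Lambda(s)$ is $c_ds^{-1}(4-s^2)^{(d-3)/2}$ times the mean of $\ell(\zeta_d^2)^2|\zeta_d|$ over pairs with $|\xi-\zeta|=s$.

On the supports of the measures, $|\zeta_d|\ge\theta\ge2|\xi_d|$. Hence $|\zeta_d|\le2\min_\pm|\zeta\pm\xi|\le Cs\sqrt{4-s^2}$, and so $\Lambda\le C(d)$. For $\delta\le s\le2-\delta$, a fixed proportion of the pairs have $|\zeta_d|\ge c(d,\delta)$. So $\Lambda\ge c(d,\delta,N)$ there, for small $\varepsilon$.

Split $\mathsf a=\mathsf a_1+\mathsf a_2$ with $\mathsf a_1=\mathsf a1_{F_0}$, and correspondingly $\mathcal A=\mathcal A_1+\mathcal A_2$. Recall that $\|\mathsf a_2\|_2^2\le C(d)w_0B$. By the hypothesis of the proposition, we can fix $w_0$ so small that the average of $\mathcal I(\mathsf a_1)-4\mathcal I(\mathsf a_2)$ is $\gtrsim B$. Choose a frame in which it is at least its average. By (5.10),
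$$\|\mathcal A_1(u,U)\|_{\rm HS}-\|\mathcal A_2(u,U)\|_{\rm HS}\ge c_1\sqrt B,\tag{5.11}$$
with $c_1>0$ independent of $\varepsilon$. Here and below, $\beta$ is fixed so small that every factor $\theta^{-C}$ hidden in $\lessapprox$ is at most $\varepsilon^{-1/4}$.

### Step 6. The contradiction

Apply Step 1 to $\tilde u+\tilde U$ on the direct sum of the two parameter spaces. Including the removals below, we remove $\lessapprox\varepsilon^{20}B$ dimensions from the first space and $\lessapprox\varepsilon^{12}B$ from the second.

Lemmas 5(a) and 7(a) give $\|\tilde u\|_w^{\rm HS}+\|\tilde U\|_w^{\rm HS}\lessapprox\sqrt B$. By (5.1) and (5.7), removals from the second space allow us to assume
$$\|\tilde u\|_*^{\rm HS}\lessapprox\sqrt B,\quad\|\tilde U\|_*\lessapprox\varepsilon^{-7/2},\quad\|\mathcal A(\tilde U,\tilde U)\|\lessapprox\varepsilon^{-9},$$
and also $\|\mathcal A(y,\tilde U)\|\lessapprox\varepsilon^{-15/2}[y]_{\tau_j}$ for all $y$ and $j$. We now estimate the blocks of $\mathcal A^+$.

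*First diagonal block.* Before removal, $\operatorname{tr}\mathcal A(u,u)=\int\mathsf a\,(A_u(x,x)-1)\,dx$, because $\int\mathsf a=0$. This is $\lessapprox\varepsilon^{10}B$ by Lemma 7(b). By (5.1), removal changes it by $\lessapprox(\varepsilon^{20}B)^{1/2}\sqrt B$. The terms containing some $y_j$, and the error (5.2), contribute $\lessapprox\varepsilon^{10}B$ by (5.1) and (5.9). Hence
$$\operatorname{tr}\mathcal A^+(\tilde u,\tilde u)\lessapprox\varepsilon^{10}B.$$

*Second diagonal block.* By (5.2), $\|\mathcal A^+(\tilde U,\tilde U)\|\lessapprox\varepsilon^{-9}$.

*Off-diagonal block.* By (5.8), $\|\mathcal A_1(u,U)\|\lessapprox\varepsilon^{-5-1/2}$. So removal lowers the left side of (5.11) by $\lessapprox\varepsilon^{1/2}\sqrt B$. The remaining terms have the following HS norms:

* $\mathcal A(u,U_1+U_2)$ is $\lessapprox\varepsilon^{1/2}\sqrt B$, by (5.1) and (5.7).
* Each $\mathcal A(y_j,\tilde U)$ is $\lessapprox\varepsilon^{10-15/2}\sqrt B$.
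* The error (5.2) is $\lessapprox(\varepsilon^{10-7/2}+\varepsilon^{1/2})\sqrt B$.

Thus $\|\mathcal A^+(\tilde u,\tilde U)\|_{\rm HS}\ge\frac12c_1\sqrt B$ for small $\varepsilon$.

Since $\mathcal A^+\ge0$, the Cauchy–Schwarz inequality gives
$$\tfrac14c_1^2B\le\operatorname{tr}\mathcal A^+(\tilde u,\tilde u)\cdot\|\mathcal A^+(\tilde U,\tilde U)\|\lessapprox\varepsilon B.$$
This is false for a sufficiently small $\varepsilon=\varepsilon(d,\delta)$. ∎

## 6. Proof of Theorem 1

Suppose that (2.2) fails, so that $m/B\to0$ along a sequence of open sets. The notation $o(\cdot)$ refers to this sequence, with all other parameters fixed. From now on, the spaces $\mathcal H_\tau$ refer to the weight $w$.

Plancherel's theorem and Lemma 4, with $|e|=1/\delta$, give $\int_{|\eta|<\delta}|\eta|^2|\hat\chi|^2\lesssim\delta B$. Together with Proposition 8, this shows that
$$\int_{|\eta|<R}|\eta|^2|\hat\chi|^2=o(B)\qquad\text{for every }R<2.\tag{6.1}$$
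In particular, $\|\nabla\rho\|_2=o(\sqrt B)$. For any fixed smooth symbol $c$ of order zero and any $|f|\le1$, it follows that
$$\|[c(D),\rho]f\|_2\le\big\||x|\check c\big\|_1\|\nabla\rho\|_2=o(\sqrt B).\tag{6.2}$$

Call an operator *negligible* if its form on $\mathcal H_1\times\mathcal H_1$ has HS norm $o(\sqrt B)$.

**Lemma 9.** *Let $p\in C_c^\infty$. Let $|k|\le CK$, with $\int k=0$ and Fourier support in $\{|\eta|<2\}$. Then $\operatorname{Op}[k*\gamma,p]$ is negligible.*

*If $p$ vanishes on the diagonal, then $\operatorname{Op}[w,p]$ is negligible. So is $\operatorname{Op}[\gamma,p]$, if in addition $p$ is supported in $\{|\xi-\zeta|<2\}$.*

*Proof.* By (6.1) and (6.2), $\|c(D)\gamma\|_2=o(\sqrt B)$ for every $c\in C_c^\infty(\{0<|\eta|<2\})$.

Split $k=k'+k''$ with $k'=\Phi(LD)k$, so that $\|k'\|_1=O(1/L)$. By Lemma 6, the first part of the form has trace norm $O(B/L)$, and the second has HS norm $o(\sqrt B)$. The whole form has bounded operator norm, because $|k*\gamma|\le Cw$. Pairing the form with its two parts shows that its squared HS norm is $O(B/L)+o(B)$. Let $L\to\infty$.

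The remaining statements follow from Lemma 6(ii). ∎

### A source supported in the complement

Put
$$\mathcal Bu=-\operatorname{div}(\gamma\nabla u)+\gamma u.$$
This distribution vanishes in $\Omega$. Its symbol $1+\xi\cdot\zeta$ vanishes at antipodal points of $\mathbb S$, which is exactly where Lemma 5(b) gives no information.

**Lemma 10.** *For small $\theta>0$ and $u$ with Fourier support in $\mathbb B_3$,*
$$\mathcal Bu-2wu=PTu+\mathcal Lu+\mathcal Gu+\mathcal MPu.\tag{6.3}$$
*Here $\mathcal G$ is negligible and has range with Fourier support in $\mathbb B_2$. As maps $L^2(w)\to L^2(1/w)$, we have $\|\mathcal L\|\lesssim\theta^{1/2}$ and $\|\mathcal M\|\le C_\theta$. Also $\|Tu\|_{H^1}+\|PTu\|_{\mathcal Y}\le C_\theta\|u\|_w$.*

*Proof.* The left side is $\operatorname{Op}[\gamma,p]u$, where
$$p=1+\xi\cdot\zeta-2\hat K(\zeta-\xi)=\tfrac12|\xi+\zeta|^2-\tfrac12P(\xi)-\tfrac12P(\zeta)-2\hat K(\zeta-\xi).$$
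Let $\Psi(\xi)=\frac12|\xi|^2\Phi(\xi/\theta)$ and $\mathcal L=\operatorname{Op}[\gamma,\Psi(\xi+\zeta)]$. Then
$$\langle\mathcal Lu,y\rangle=\iint\gamma(x)\check\Psi(e)\,u(x+e)\overline{y(x-e)}\,de\,dx.$$
By (2.1), $|\check\Psi|\lesssim\theta^2K_\theta\lesssim\theta^{1/2}K$. Cauchy–Schwarz gives the bound on $\mathcal L$.

Let $0\le\Theta\le1$ be smooth, equal to 1 near $\mathbb S$, and supported where $|P|\le\theta^2/2$. Define $T=\operatorname{Op}[\gamma,\mathfrak t]$, where
$$\mathfrak t(\xi,\zeta)=\frac{1-\Theta(\zeta)}{P(\zeta)}\big(p-\Psi(\xi+\zeta)\big)-\tfrac12\Theta(\zeta).\tag{6.4}$$
The bounds on $T$ hold because $\mathcal Bu$, $wu$, $\mathcal Lu$ and $\gamma u$ are $O(\|u\|_w)$ in $\mathcal Y\subset H^{-1}$.

Put $p_1=\frac12|\xi+\zeta|^2-\Psi(\xi+\zeta)$. The remaining symbol is
$$p-\Psi-P(\zeta)\mathfrak t=\Theta(\zeta)\big(p_1-2\hat K-\tfrac12P(\xi)\big).$$
Up to a multiple of $P(\xi)$, which defines $\mathcal M$, this equals
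$$\Theta(\xi)\Theta(\zeta)\Big[\big(p_1-2|\xi|^2\hat\varphi(\zeta-\xi)\big)+2|\xi|^2(\hat\varphi-\hat K)(\zeta-\xi)\Big].$$
The first summand vanishes on the diagonal. By the parallelogram law, it is supported where $|\xi-\zeta|^2\le4-2\theta^2$. Both summands are therefore negligible by Lemma 9. ∎

Let $\mathcal D$ be the completion of $C_c^\infty(\mathbb R^d)$ in $\|\cdot\|_\#$. Note that $\|f\|_{\mathcal D^*}\le\|f\|_{\mathcal Y}$.

**Lemma 11.** *Let $y,f$ be fields with $Py=f$ in $\Omega$. Suppose that $\|y\|_\#$ is bounded along the sequence and that $\|y\|_\#^{\rm HS}+\|f\|_{\mathcal Y}^{\rm HS}\lesssim\sqrt B$. Then*
$$\operatorname{tr}q(y,y)\ge-C(d)\sqrt B\,\|f\|_{\mathcal D^*}^{\rm HS}-o(B).$$

*Proof.* For $\phi\in C_c^\infty$, put $u=\Phi\phi$. Then $[u]_1\lesssim\|\phi\|_\#$ and $\|\phi-u\|_{H^1}\lesssim\|P\phi\|_{\mathcal Y}$. Pair (6.3) with $u$, for a fixed small $\theta=\theta(d)$, and absorb the term containing $\mathcal L$. This gives
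$$\|\phi\|_\#^2\lesssim\langle\mathcal B\phi,\phi\rangle+\|P\phi\|_{\mathcal Y}^2+|\langle\mathcal Gu,u\rangle|.$$
Consider the bounded nonnegative form $\mathcal E(\phi)=\langle\mathcal B\phi,\phi\rangle+\|P\phi\|_{\mathcal Y}^2$ on $\mathcal D$. Since $\mathcal G$ is negligible, the spectral subspace of $\mathcal E$ below some $c(d)>0$ has dimension $o(B)$.

Remove $o(B)$ dimensions so that $f$ annihilates this subspace. Then $|\langle f,\phi\rangle|\lesssim\|f\|_{\mathcal D^*}\mathcal E(\phi)^{1/2}$ for every $\phi$. The Riesz representation theorem gives, linearly in $f$,
$$f=Pz+\gamma G_0-\operatorname{div}(\gamma G),\qquad\|z\|_{\mathcal X}+\|G_0\|_\gamma+\|G\|_\gamma\lesssim\|f\|_{\mathcal D^*}.$$
Thus $y-z$ is a solution and $\|z\|_\#\lesssim\|f\|_{\mathcal Y}$. After removing $m$ more dimensions, $q(y-z,y-z)\ge0$. By (2.3), for each value of the parameter,
$$q(y,y)\ge-C(\|y\|_\#+\|z\|_\#)\|z\|_{\mathcal X}.$$
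Sum over an orthonormal basis. The removed dimensions contribute $o(B)$ to the trace. ∎

### A detuned beam

Fix a small $\theta$, and then $\alpha>0$ small depending on $\theta$. Choose real $h,b\in C_c^\infty$ with $h=\sqrt{1-|\xi'|^2}$ and $b=h^{-1/2}$ for $|\xi'|\le\frac12$. Take the beam (4.3) with damping $\alpha^2w$ and
$$\mathcal V=-\alpha\,b(D')\,w\,b(D').$$

Let $u=a(D)v_1$, where $a$ is a fixed real bump function supported within $\frac1{10}$ of $e_d$. Normalize $a$ so that $\nu$ is a probability measure. Let $u_1$ be $v_1$ smoothly cut off to frequencies within $\frac13$ of $e_d$, with cutoff equal to 1 within $\frac14$. By (4.4) and Lemma 7(a),
$$[u_1]_1\le C_\alpha,\qquad\|u_1\|_w^{\rm HS}\lesssim\sqrt B,\qquad\|Pu_1\|_{1/w}^{\rm HS}\lesssim\alpha\sqrt B.$$

The equation for $v_1$ gives $Pu=-\alpha\operatorname{Op}[w,\pi]u_1+f_1$, where
$$\pi(\xi,\zeta)=(\zeta_d+h(\zeta'))a(\zeta)b(\zeta')b(\xi'),\qquad\|f_1\|_{1/w}^{\rm HS}\lesssim\alpha^2\sqrt B.$$
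The function $\pi(\xi,\xi)-2a(\xi)$ is a smooth multiple of $P(\xi)$. By Lemma 9,
$$Pu=-2\alpha wu+\alpha\mathcal G'u_1+f_2,$$
with $\mathcal G'$ negligible and $\|f_2\|_{1/w}^{\rm HS}\lesssim\alpha^2\sqrt B$.

Put $y=u-\alpha Tu$. By (6.3), $Py=-\alpha\mathcal Bu+f$, where
$$\|f\|_{\mathcal Y}^{\rm HS}\le C_\theta\alpha\sqrt B,\qquad\|f\|_{\mathcal D^*}^{\rm HS}\le\big(C\alpha\theta^{1/2}+C_\theta\alpha^2+o(1)\big)\sqrt B.$$
Since $\mathcal Bu=0$ in $\Omega$, Lemma 11 gives
$$\operatorname{tr}q(y,y)\ge-\big(C\alpha\theta^{1/2}+C_\theta\alpha^2+o(1)\big)B.\tag{6.5}$$

### Computing the trace

Let $A$ be the covariance of $u$, and put $\phi_x=\check\Phi(\cdot-x)$. Then
$$\operatorname{tr}q(Tu,u)=\iint A(x,\tilde x)\,q(T\phi_x,\phi_{\tilde x})\,dx\,d\tilde x.$$
The operators making up $T$ are local or have rapidly decreasing kernels. So the bounds on $T$, and (2.3), persist under conjugation by polynomial weights. Since $\|\langle\cdot-x\rangle^M\phi_x\|_w^2\le C_Mw(x)$, we obtain
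$$|q(T\phi_x,\phi_{\tilde x})|\le C_{\theta,M}\,w(x)\langle x-\tilde x\rangle^{-M}\quad\text{for every }M.$$
By Lemma 7(b), replacing $A$ by $A^0$ thus costs $O_\theta(\alpha B)$. Evaluating on plane waves gives
$$\operatorname{tr}q(Tu,u)=(2\pi)^{-d}\iint\hat\gamma(\eta)\overline{\hat\chi(\eta)}\,(\xi\cdot\eta)\,\mathfrak t(\xi,\xi+\eta)\,d\eta\,d\nu(\xi)+O_\theta(\alpha B).\tag{6.6}$$

Next, by (2.4),
$$\operatorname{tr}q(u,u)=\tfrac12\int\chi\,\Delta\big(A(x,x)\big)\,dx+\operatorname{Re}\operatorname{tr}\int\chi\,\bar u\,Pu.$$
The function $A(x,x)-1$ is $O(\alpha w)$ and has Fourier support in $\mathbb B_{1/5}$. So the first term is $o(B)$ by (6.1).

In the second term, insert $Pu=-\alpha\operatorname{Op}[w,\pi]u_1+f_1$ and pass to the free covariance, at a cost $O(\alpha^2B)$. By (6.1), replacing $\pi(\xi,\xi+\eta)$ by $\pi(\xi,\xi)=2a(\xi)$, for $\xi\in\mathbb S$, costs $o(B)$. The result is $-2\alpha\int\chi w$.

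Since $\int\gamma\chi=0$, these computations give
$$\operatorname{tr}q(y,y)=2\alpha\langle\gamma,\Sigma(D)\chi\rangle+O_\theta(\alpha^2B)+o(B),\tag{6.7}$$
where $\Sigma$ is the even part of
$$1-\hat K(\eta)-\int(\xi\cdot\eta)\,\mathfrak t(\xi,\xi+\eta)\,d\nu(\xi).$$
The function $\Sigma$ is $O_\theta(|\eta|)$, and it is a smooth symbol of order zero for $|\eta|\ge1$.

**Claim.** *For small $\theta$ we have $\Sigma\ge2c_0$ on $\{|\eta|\ge2\}$, where $c_0=c_0(d)>0$.*

Let $|\xi|=1$, $|\eta|\ge2$ and $\zeta=\xi+\eta$. Then $\hat K(\eta)=0$ and $|\xi+\zeta|^2\le2P(\zeta)$. By (6.4), this gives $|\mathfrak t|\le\frac12$. It also gives
$$\mathfrak t=\frac{2+\xi\cdot\eta}{|\eta|^2+2\xi\cdot\eta}\qquad\text{whenever }|2\xi+\eta|\ge3\theta.$$
The points $\xi$ with $|2\xi\pm\eta|<3\theta$ for one of the signs contribute $O(\theta^{d-1})$ to $\Sigma$. For all other $\xi$, the even part of $1-(\xi\cdot\eta)\mathfrak t$ is
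$$\frac{|\eta|^2\big(|\eta|^2-(\xi\cdot\eta)^2\big)}{|\eta|^4-4(\xi\cdot\eta)^2}\ \ge\ 1-\frac{(\xi\cdot\eta)^2}{|\eta|^2}.$$
Because $d\ge2$, the $\nu$-integral of the right side is bounded below by a positive constant. This proves the claim.

Choose a smooth real symbol $\Sigma_1$ of order zero such that $\Sigma_2=c_0+\Sigma_1^2$ agrees with $\Sigma$ outside some ball $\mathbb B_R$ with $R<2$. Put $g=\chi-\rho$. Then $\|g\|_2^2\le\|g\|_1=2B$ and $\|\gamma\|_2^2\le B$. By (6.1),
$$\|\Sigma(D)\chi-\Sigma_2(D)g\|_2=o(\sqrt B).$$
Now write $\gamma=\rho(1-\rho)-\rho g$. The first term has Fourier support in $\mathbb B_{1/5}$, so its pairing with $\Sigma_2(D)g$ is $o(B)$ by (6.1). For the second term, commute $\Sigma_1(D)$ with $\rho$, using (6.2). We obtain
$$\langle\gamma,\Sigma(D)\chi\rangle\le-c_0\int\rho g^2+o(B).$$

Comparison with (6.5) and (6.7) gives
$$\limsup B^{-1}\int\rho g^2\le C\theta^{1/2}+C_\theta\alpha.$$
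Letting $\alpha\to0$ and then $\theta\to0$, we conclude that $\int\rho g^2=o(B)$.

### The remaining case

We have $(\int\rho\gamma)^2\le B\int\rho^2\gamma\le B\int\rho g^2=o(B^2)$. Also $\|(K-\varphi)*\chi\|_2=o(\sqrt B)$, by (6.1). Therefore
$$\int\chi w=\int(K*\chi)\gamma=o(B),\qquad\int w^2\le\int w\,(K*\varphi*\chi)\lesssim\int\chi w=o(B).\tag{6.8}$$
In other words, most of $B$ comes from regions where $\Omega$ is sparse.

Keep the same beam $u$. The distribution $\mathcal Nu=-\nabla\chi\cdot\nabla u$ vanishes in $\Omega$. Writing $\chi=g+\rho$ and integrating by parts in the first term gives $\|\mathcal Nu\|_{\mathcal Y}\lesssim\|u\|_w$.

Put $T'=(1-\Phi)P^{-1}\mathcal N$. This operator satisfies the bounds stated for $T$, with constants depending only on $d$. In $\Omega$ we have $PT'u=-\chi\,\Phi\mathcal Nu$. Since $\Phi\mathcal Nu=-\Phi\big((\Phi_1\nabla\chi)\cdot\nabla u\big)$ and $|\Phi_1\nabla\chi|\lesssim w$, Lemma 7(a) gives
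$$\big(\|\chi\,\Phi\mathcal Nu\|_{1/w}^{\rm HS}\big)^2\lesssim\int\chi w=o(B).$$
Apply Lemma 11 to $y'=u-\sqrt\alpha\,T'u$. It yields
$$\operatorname{tr}q(y',y')\ge-C\alpha B-o(B).\tag{6.9}$$

On the other hand, exactly as in (6.6),
$$\operatorname{tr}q(T'u,u)=(2\pi)^{-d}\iint|\hat\chi(\eta)|^2(\xi\cdot\eta)^2\,\frac{1-\Phi(\xi+\eta)}{P(\xi+\eta)}\,d\eta\,d\nu(\xi)+O(\alpha B).$$
The integrand is nonnegative, and the integral is $\gtrsim\int_{|\eta|\ge4}|\hat\chi|^2$. Moreover, by (6.8),
$$B=(2\pi)^{-d}\int(1-\hat\varphi)|\hat\chi|^2\lesssim\|\Phi_1\nabla\chi\|_2^2+\int_{|\eta|\ge4}|\hat\chi|^2=o(B)+\int_{|\eta|\ge4}|\hat\chi|^2.$$
We showed above that $|\operatorname{tr}q(u,u)|\le C\alpha B+o(B)$. Hence
$$\operatorname{tr}q(y',y')\le\big(-c\sqrt\alpha+C\alpha+o(1)\big)B,$$
where $c,C>0$ depend only on $d$. For small $\alpha$, this contradicts (6.9). Thus (2.2) holds, and Theorem 1 is proved. ∎
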